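\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\ass}[2]{\par\medskip\noindent{\bf #1.} {\sl #2}\par\medskip}
\newcommand{\g}{\mathfrak g}\newcommand{\m}{\mathfrak m}\newcommand{\n}{\mathfrak n}
\newcommand{\cc}{\mathfrak c}\newcommand{\y}{\mathfrak y}\newcommand{\oo}{\mathfrak o}
\newcommand{\cO}{\mathcal O}\newcommand{\cS}{\mathcal S}
\newcommand{\WF}{\operatorname{WF}}\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Ind}{\operatorname{Ind}}\newcommand{\rk}{\operatorname{rk}}
\newcommand{\pr}{\operatorname{pr}}
\begin{document}

\title{Wave front sets and the Aubert involution:\\ an uncertainty principle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract.} Let $G$ be a connected reductive group over a $p$-adic field, and let $\pi$ be an irreducible representation of $G$. We prove that $\pi$ and its Aubert dual cannot both have small wave front sets: their Gelfand--Kirillov dimensions add up to at least $\dim G/P_0$, where $P_0$ is a minimal parabolic subgroup, plus a term given by the cuspidal support. There is no hypothesis on $G$, on $p$ or on the depth of $\pi$.

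\bigskip
{\bf Introduction}

\medskip
Let $F$ be a finite extension of $\mathbb Q_p$ and let $G$ be a connected reductive group over $F$, with Lie algebra $\g$. We use the same letter for an algebraic group and for its group of $F$-points. Let $\pi$ be an irreducible smooth complex representation of $G$. Its local character expansion attaches a coefficient $c_{\cO}(\pi)$ to each nilpotent orbit $\cO\subset\g$. The wave front set $\WF(\pi)$ is the closure of the union of the orbits with $c_{\cO}(\pi)\ne0$. We put
$$d(\pi)=\tfrac12\max\{\dim\cO\;;\ \cO\subset\WF(\pi)\}.$$
This is the Gelfand--Kirillov dimension of $\pi$.

Let $\hat\pi$ be the Aubert dual of $\pi$, and let $N_0$ be the unipotent radical of a minimal parabolic subgroup of $G$. The involution exchanges the trivial representation, for which $d=0$, and the Steinberg representation, for which $d=\dim N_0$. On the other hand, it fixes every cuspidal representation. The problem treated here is to decide how small $\pi$ and $\hat\pi$ can be at the same time. For a Levi subgroup $M$, write $\rk M$ for the split rank of its derived group.

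\ass{Theorem}{Let $\pi$ be an irreducible representation of $G$, and let $M$ be the Levi subgroup of its cuspidal support. Then
$$d(\pi)+d(\hat\pi)\ \geq\ \dim N_0+\rk M .$$
If $[\g,\g]$ is simple over $F$, the left-hand side equals $\dim N_0$ if and only if $\pi$ or $\hat\pi$ is finite-dimensional.}

The bound is attained by the Steinberg representation and by some cuspidal representations, cf. 5.1. The dual $\hat\pi$ enters the proof only because it is a quotient of an induced representation of which $\pi$ is a subrepresentation. For such pairs we have a more precise result. Write $I_P^G$ for normalized induction.

\ass{Theorem}{Let $P=MN$ be a parabolic subgroup of $G$ and let $\sigma$ be an irreducible cuspidal representation of $M$. Let $\pi$ be an irreducible subrepresentation and $\pi'$ an irreducible quotient of $I_P^G(\sigma)$. Then
$$d(\pi)+d(\pi')\ \geq\ \dim N+2d(\sigma).$$}

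Wave front sets are known in terms of parameters for $GL(n)$ \cite{MW} and for unipotent representations with real infinitesimal character \cite{CMO1}. In those cases a comparison of $\pi$ with $\hat\pi$ is a combinatorial question. In general the wave front set is not known, and it need not be the closure of one geometric orbit \cite{T}. The conjecture of \cite{CK} and \cite{HLLS} bounds it from above in terms of the Langlands parameter of $\hat\pi$; see \cite{AC} for classical groups. Less is known from below. Gielen \cite{Gi} bounds $d(\pi)$ from below for cuspidal representations of depth zero of split groups. For any cuspidal $\pi$, the inequality of the first theorem follows quickly from a theorem of Gomez, Gourevitch and Sahi \cite{GGS2}, cf. 4.3. A different uncertainty principle, between $d(\pi)$ and the decay of coefficients, is proved for $GL(n)$ in \cite{DGM}. We know of no earlier inequality between $d(\pi)$ and $d(\hat\pi)$ valid for all representations, and no earlier statement of one as a conjecture.

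The proof does not compute either wave front set. Suppose first that $P$ is minimal and $\sigma$ is a character. The product of a function in $\pi\subset I_P^G(\sigma)$ and a function in $\pi'^\vee\subset I_P^G(\sigma^{-1})$ is a density on $P\backslash G$. Every nonzero invariant space of densities contains the Steinberg representation. So the Steinberg representation is a subquotient of $\pi\otimes\pi'^\vee$, and this forces the inequality. In general we choose a nilpotent element $e$ in the wave front set of $\sigma$, and we replace $G$ by the reductive centralizer $C$ of $e$. We construct a nonzero map from a generalized Whittaker quotient of $\pi\otimes\pi'^\vee$ to a principal series of $C$. The exponent of this principal series is always strictly dominant, whatever the central character of $\sigma$ may be. Hence the image of the map is large.

Section 1 collects known facts. Section 2 bounds the size of the constituents of a Whittaker quotient. It uses the compact subgroups of M\oe glin and Waldspurger \cite{MW}; an Archimedean statement of the same kind is in \cite{GS}. Section 3 constructs the map to the principal series, using the deformation of unipotent subgroups of \cite{GGS1}. The theorems are proved in Section 4, and Section 5 gives examples.

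\section{Recollections}

\subsection{Notation}

Let $\oo$ be the ring of integers of $F$, $\varpi$ a uniformizer and $q=|\oo/\varpi\oo|$. Fix a character $\psi$ of $F$ which is trivial on $\oo$ and not on $\varpi^{-1}\oo$. We identify $\g$ with its dual by the trace form $\langle\ ,\ \rangle$ of a faithful representation of $G$. This form is nondegenerate on the Lie algebra of every reductive subgroup. For a lattice $\Lambda\subset\g$, put $\Lambda^\perp=\{X;\ \langle X,\Lambda\rangle\subset\oo\}$. For $\zeta\in\g$, put $\psi_\zeta(\exp X)=\psi(\langle\zeta,X\rangle)$ whenever this makes sense.

If a group acts linearly on a space $E$, we write $|\det E|$ for the character $g\mapsto|\det(g|E)|$. For $P=MN$, we put $\delta_P=|\det\n|$. Unnormalized induction is written $\Ind$, so that $I_P^G(\sigma)=\Ind_P^G(\delta_P^{1/2}\sigma)$. The normalized Jacquet functor is $r_P$. The maximal split central torus of $M$ is $A_M$. ``Cuspidal'' means supercuspidal. For the standard properties of Jacquet modules we refer to \cite{Re}.

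\subsection{Characters of small compact subgroups}

Fix an irreducible representation $\pi$ of $G$. By \cite{HC}, for $f$ supported in a sufficiently small neighbourhood of $0$ in $\g$,
$$\operatorname{tr}\pi(f\circ\log)=\sum_{\cO}c_{\cO}(\pi)\mu_{\cO}(\hat f),\qquad \hat f(X)=\int f(Y)\psi(\langle X,Y\rangle)\,dY .$$
Here $\mu_{\cO}$ is the invariant measure on $\cO$. Each nilpotent orbit is stable under multiplication by $a^2$ for $a\in F^\times$, and this multiplies $\mu_{\cO}$ by $|a|^{\dim\cO}$.

Call a lattice $\Lambda$ {\it small} if it lies in the above neighbourhood and $[\Lambda,\Lambda]\subset p^2\Lambda$. By the Campbell--Hausdorff formula, $\exp\Lambda$ is then a group, and
$$\log(\exp X\exp Y)\in X+Y+\tfrac12[\Lambda,\Lambda]\qquad(X,Y\in\Lambda).$$
Successive approximation modulo the $p^i\Lambda$ gives:

(1) if $\Lambda$ is the sum of submodules $\Lambda_1,\dots,\Lambda_r$, then $\exp\Lambda=\exp\Lambda_1\cdots\exp\Lambda_r$.

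Suppose that $\langle\zeta,[\Lambda,\Lambda]\rangle\subset2\oo$. Then $\psi_\zeta$ is a character of $\exp\Lambda$, and its multiplicity in $\pi$ is
$$\sum_{\cO}c_{\cO}(\pi)\mu_{\cO}(\zeta+\Lambda^\perp).$$
This formula has three consequences. In the last two, $L$ is a lattice with $[L,L]\subset L$.

(2) If $\psi_\zeta$ occurs in $\pi|_{\exp\Lambda}$, then $\zeta+\Lambda^\perp$ meets $\WF(\pi)$.

(3) Let $\xi_0$ lie in an orbit $\cO\subset\WF(\pi)$ of dimension $2d(\pi)$. For $n$ large, the character $\psi_{\varpi^{-4n}\xi_0}$ of $\exp(\varpi^{3n}L)$ occurs in $\pi$.

Indeed, $\cO$ is the only orbit with nonzero coefficient that meets $\xi_0+\varpi^nL^\perp$. This also shows that $c_{\cO}(\pi)>0$. Taking $\zeta=0$, we obtain the following, cf. \cite{BM}.

(4) Put $K_n=\exp(\varpi^{2n}L)$. Then $\dim\pi^{K_n}\asymp q^{2nd(\pi)}$.

In particular $d(\pi^\vee)=d(\pi)$, and $d(\pi)=0$ if and only if $\pi$ is finite-dimensional.

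\subsection{Triples and slices}

Let $e\in\g$ be nilpotent. Choose an $\mathfrak{sl}_2$-triple $(e,h,f)$, with the sign convention $[h,e]=-2e$, $[h,f]=2f$. If $e=0$, take $h=f=0$. Let $\g_j$ be the eigenspace of $\operatorname{ad}h$ for the eigenvalue $j$. The element $h$ comes from a cocharacter, whose value at $\varpi$ we denote by $t$. Thus $\Ad(t)=\varpi^j$ on $\g_j$.

Put $\omega(X,Y)=\langle e,[X,Y]\rangle$. This form pairs $\g_j$ with $\g_{2-j}$. Its radical is the centralizer $\g^e$, which lies in $\g_{\leq0}$. So $\omega$ is nondegenerate on $\g_1$. If $\y\subset\g_1$ is isotropic, $\psi_e$ is a character of $\exp(\y\oplus\g_{\geq2})$.

Let $\cS=e+\g^f$ be the Slodowy slice. It is transverse to the orbits that it meets. Hence, when it is nonempty, $\cO\cap\cS$ is a manifold of dimension $\dim\cO-\dim G\cdot e$. For $n\in\mathbb Z$, the map
$$\kappa_n(X)=\varpi^{2n}\Ad(t^n)X$$
preserves $\cS$ and every nilpotent orbit. It multiplies the component in $\g_0$ by $\varpi^{2n}$.

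\subsection{Cuspidal representations}

Let $\sigma$ be an irreducible cuspidal representation of a connected reductive group $M$. There is a triple $(e,h,f)$ in $\m$ such that:

(1) $\dim M\cdot e=2d(\sigma)$;

(2) $\sigma$ has a nonzero linear form which transforms by $\psi_e$ under $\exp\m_{\geq2}$;

(3) $e$ does not lie in the Lie algebra of a proper Levi subgroup of $M$ defined over $F$.

Indeed, for an irreducible representation, the maximal orbits of the wave front set are the maximal orbits which support a generalized Whittaker model. This is \cite{MW}, completed by \cite{V} for $p=2$. For a cuspidal representation, these orbits satisfy (3) by \cite{GGS2}.

\subsection{The Aubert involution}

Let $\pi$ be irreducible. Choose $P=MN$ and an irreducible cuspidal $\sigma$ such that $\pi\subset I_P^G(\sigma)$. Then

(1) $\hat\pi$ is a quotient of $I_P^G(\sigma)$.

Let $\bar P$ be the opposite parabolic subgroup. By \cite{A}, th\'eor\`eme 1.7, the representations $r_{\bar P}(\hat\pi)$ and $r_P(\pi)$ have the same semisimplification. So $\sigma^\vee$ is a subquotient of $r_{\bar P}(\hat\pi)^\vee=r_P(\hat\pi^\vee)$. Being cuspidal, it is also a quotient. Hence $\hat\pi^\vee$ embeds in $I_P^G(\sigma^\vee)$, which proves (1).

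\section{The size of the constituents of a Whittaker quotient}

\subsection{Statement}

Let $(e,h,f)$ be a triple in $\g$, and let $C$ be a connected reductive subgroup of $G$ which centralizes it. Assume that $\g_1=\y\oplus\y'$, where $\y$ and $\y'$ are $C$-stable Lagrangian subspaces. Put
$$\mathfrak u=\y\oplus\g_{\geq2},\qquad\mathfrak u'=\y'\oplus\g_{\leq0},\qquad U=\exp\mathfrak u .$$
Let $V$ be an irreducible representation of $G$. The space of coinvariants $V_{U,\psi_e}$ is a smooth representation of $C$, in general not admissible.

\ass{Proposition}{Let $\tau$ be an irreducible subquotient of $V_{U,\psi_e}$. There exists $s\in\WF(V)\cap\cS$ such that $\dim C\cdot s\geq2d(\tau)$. Consequently
$$2d(V)\geq\dim G\cdot e+2d(\tau).$$}

The proof occupies the rest of this section. Let $\pr:\g\to\cc$ be the orthogonal projection. Choose a lattice
$$L=L_{\y}\oplus L_{\y'}\oplus\bigoplus_{j\ne1}L_j,\qquad L_{\y}\subset\y,\quad L_{\y'}\subset\y',\quad L_j\subset\g_j,$$
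with $\omega(L,L)\subset2\oo$. Choose a lattice $L_{\cc}\subset\cc$ with $[L_{\cc},L_{\cc}]\subset L_{\cc}$ and $[L_{\cc},L]\subset L$. We write $L_{\cc}^\vee$ for its dual lattice in $\cc$.

Fix $\xi_0$ in an orbit of dimension $2d(\tau)$ contained in $\WF(\tau)$. For $n$ large, put
$$\xi=\varpi^{-4n}\xi_0,\qquad C_n=\exp(\varpi^{3n}L_{\cc}).$$
The character $\psi_\xi$ of $C_n$ occurs in $\tau$, by 1.2(3). Since $C_n$ is compact, there is a vector $v\in V$ which transforms by $\psi_\xi$ under $C_n$ and has nonzero image in $V_{U,\psi_e}$.

\subsection{A compact open subgroup}

We keep $n$ and $v$ fixed. For an integer $a$, let $L(a)$ be the lattice obtained from $L$ by replacing $L_{\y}$ with $\varpi^{-a}L_{\y}$ and $L_{\y'}$ with $\varpi^aL_{\y'}$. We still have $\omega(L(a),L(a))\subset2\oo$ and $[L_{\cc},L(a)]\subset L(a)$.

Fix $a$ so large that $\exp(\varpi^aL_{\y'}+L')$ fixes $v$ for some lattice $L'$ of $\g_{\leq0}$. Then let $m$ be large with respect to $n$ and $a$, and put
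$$\Lambda=\varpi^{3n}L_{\cc}+\varpi^mL(a),\qquad\zeta=\varpi^{-2m}e+\xi .$$
The lattice $\Lambda$ is small. We also have $\langle\zeta,[\Lambda,\Lambda]\rangle\subset2\oo$. For the term in $e$, this follows from $[\cc,e]=0$ and from the condition on $\omega$. For the term in $\xi$, it holds because $n$ and $m$ are large. We claim that

(1) the character $\psi_\zeta$ of $\exp\Lambda$ occurs in $V$.

Proof. Conjugate by $t^{-m}$. It is enough to show that the character $\psi_{e+\xi}$ of the group $R=t^{-m}(\exp\Lambda)t^m$ occurs. Let $R_v$ be the subgroup of those $r\in R$ such that $rv=\psi_{e+\xi}(r)v$. It contains $C_n$. It also contains the exponential of
$$\Ad(t^{-m})\big(\varpi^mL(a)\cap\mathfrak u'\big)=\varpi^aL_{\y'}\oplus\bigoplus_{j\leq0}\varpi^{m(1-j)}L_j .$$
Indeed, this set fixes $v$ and the character is trivial on it. By 1.2(1), it follows that $R=(R\cap U)R_v$.

The projection of $v$ to the $\psi_{e+\xi}$-isotypic space of $R$ is therefore equal to its projection to the $\psi_e$-isotypic space of $R\cap U$. The latter has the same image as $v$ in $V_{U,\psi_e}$. So it is nonzero. $\square$

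By 1.2(2), there exists $x\in\WF(V)\cap(\zeta+\Lambda^\perp)$. For $m$ large we have $\xi\in\varpi^{-m}L(a)^\perp$. Thus

(2) $\varpi^{2m}x=e+\varpi^mz$ with $z\in L(a)^\perp$, and $\pr(x)\in\xi+\varpi^{-3n}L_{\cc}^\vee$.

\subsection{Moving the point into the slice}

We prove the following assertion.

(1) There is a bounded set $\Omega\subset\cc$, independent of $n$, such that for every large $n$ some $s_n\in\WF(V)\cap\cS$ satisfies
$$\pr(s_n)\in\varpi^{-4n}\xi_0+\varpi^{-3n}L_{\cc}^\vee+\Omega .$$

Proof. The map $(Y,w)\mapsto\Ad(\exp Y)(e+w)$ from $[f,\g]\times\g^f$ to $\g$ is an analytic isomorphism near $(0,0)$. For $m$ large we can therefore write
$$e+\varpi^mz=\Ad(\exp Y)(e+w),\qquad Y=\varpi^mY^0+O(\varpi^{2m}),\quad w=O(\varpi^m).$$
Here $Y^0\in[f,\g]$ is defined by $z-[Y^0,e]\in\g^f$. The implied constants may depend on $a$, but not on $m$. Note that $e+w\in\WF(V)$.

Let $X\in L_{\cc}$. We have $\langle X,e\rangle=\langle X,[Y,e]\rangle=0$. We also have
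$$\langle X,[Y,w]\rangle=\langle[w,X],Y\rangle=0,$$
because $[w,X]\in\g^f$ is orthogonal to $[f,\g]$. Finally, $\langle X,[Y,[Y,e]]\rangle=\omega([X,Y],Y)$. Expanding $\Ad(\exp Y)$ and dividing by $\varpi^{2m}$, we obtain
$$\langle X,x\rangle=\varpi^{-2m}\langle X,w\rangle+\tfrac12\omega([X,Y^0],Y^0)+O(\varpi^m).\leqno(2)$$

We show that the second term on the right is bounded independently of $n$, $a$ and $m$. It is half the sum of the terms $\omega([X,Y^0_j],Y^0_{2-j})$, and $Y^0_j$ depends linearly on the component $z_{j-2}$. For $j\ne1$, this component lies in a lattice independent of $a$, so the corresponding terms are bounded.

For $j=1$, we have $z_{-1}=[Y_1^0,e]$. So $Y^0_1$ lies in the dual of $L(a)\cap\g_1$ for the form $\omega$. The components of $Y^0_1$ in $\y$ and $\y'$ are therefore $O(\varpi^{-a})$ and $O(\varpi^a)$, with constants independent of $a$. The operator $\operatorname{ad}X$ preserves $\y$ and $\y'$, and these spaces are isotropic. Hence $\omega([X,Y^0_1],Y^0_1)$ involves only products of one component with the other, and it is bounded.

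Now take $m$ so large that the last term of (2) lies in $\oo$, and put $s_n=\kappa_{-m}(e+w)$. Then $\pr(s_n)=\varpi^{-2m}\pr(w)$. Assertion (1) follows from (2) and 2.2(2). $\square$

\subsection{Proof of Proposition 2.1}

The points $\kappa_{2n}(s_n)$ lie in $\WF(V)\cap\cS$, and their projections to $\cc$ tend to $\xi_0$. The dimension of orbits is lower semicontinuous. So, for $n$ large, the point $s=\kappa_{2n}(s_n)$ satisfies
$$\dim C\cdot s\geq\dim C\cdot\pr(s)\geq\dim C\cdot\xi_0=2d(\tau).$$
Let $\cO$ be the $G$-orbit of $s$. Then $C\cdot s\subset\cO\cap\cS$, and this manifold has dimension at most $2d(V)-\dim G\cdot e$. $\square$

\section{A linear form on the tensor product}

\subsection{The data}

Let $P=MN$, $\sigma$, $\pi$ and $\pi'$ be as in the second theorem. Put $\pi_1=\pi$ and $\pi_2=\pi'^\vee$, so that
$$\pi_1\subset I_P^G(\sigma),\qquad\pi_2\subset I_P^G(\sigma^\vee).$$
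Choose a triple $(e,h,f)$ in $\m$ as in 1.4. Let $C$ be the identity component of its centralizer in $G$. Choose a cocharacter $\lambda$ of $A_M$ whose weights are positive on $\n$.

The torus $A_M$ lies in $C$. By 1.4(3), it is a maximal split torus of $C$. Hence $P_C=C\cap P$ is a minimal parabolic subgroup of $C$. Its Levi subgroup is $M_C=C\cap M$ and its unipotent radical is $N_C=C\cap N$.

We use a tilde for doubled objects:
$$\tilde G=G\times G,\qquad\tilde\n=\n\oplus\n,\qquad\tilde\m=\m\oplus\m .$$
We equip $\tilde\g$ with the triple $\tilde e=(e,-e)$, $(h,h)$, $(f,-f)$. From now on $\omega$ denotes the form attached to $\tilde e$, and $\theta=\psi_{\tilde e}$. The diagonal embedding is written $\Delta$. The group $C$ is embedded diagonally.

The diagonal and the antidiagonal of $\tilde\g_1=\g_1\oplus\g_1$ are complementary $C$-stable Lagrangian subspaces. So Proposition 2.1 applies to
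$$V=\pi_1\boxtimes\pi_2,\qquad U=\exp(\Delta\g_1\oplus\tilde\g_{\geq2}).$$
Let $\chi$ be the character $|\det\n^e|$ of $M_C$, extended trivially to $P_C$.

\ass{Proposition}{There is a nonzero linear form on $V$ which transforms by $\theta$ under $U$ and by $\chi$ under $P_C$.}

It is proved in 3.2 and 3.3.

\subsection{The cuspidal pairing}

Put $U_M=\exp\m_{\geq2}$. For $w\in\sigma$ and $w'\in\sigma^\vee$, define
$$B(w,w')=\int_{U_M}\langle uw,w'\rangle\,\psi_e(u)^{-1}\,du .$$
The integrand has compact support, because $\sigma$ is cuspidal. We claim that

(1) $B\ne0$.

Let $\ell$ be the linear form of 1.4(2), and let $Z$ be the centre of $M$. The orthogonality relations give a constant $c\ne0$ such that
$$\int_{Z\backslash M}\langle g^{-1}w,w'\rangle\,gw''\,dg=c\,\langle w'',w'\rangle\,w\qquad(w''\in\sigma).$$
Apply $\ell$ and integrate first over $U_M$. We obtain
$$\int_{ZU_M\backslash M}B(w,gw')\,\ell(gw'')\,dg=c\,\langle w'',w'\rangle\,\ell(w).$$
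The right-hand side is not identically zero, which proves (1).

The group $\exp(\Delta\m_1\oplus\tilde\m_{\geq2})$ consists of the pairs $(u,u')$ of elements of $\exp\m_{\geq1}$ such that $u'^{-1}u\in U_M$. On it, $\theta(u,u')=\psi_e(u'^{-1}u)$. The character $\psi_e$ of $U_M$ is invariant under conjugation by $\exp\m_{\geq1}$. A change of variable then gives
$$B(uw,u'w')=\theta(u,u')B(w,w').$$
The group $M_C$ is compact modulo $A_M$, so it preserves the Haar measure of $U_M$. Hence $B$ is invariant under $M_C$ acting diagonally.

Define a linear form on $V$ by
$$\ell_\infty(f_1\otimes f_2)=B(f_1(1),f_2(1)).$$
Evaluation at $1$ maps $\pi_1$ onto $\sigma$ and $\pi_2$ onto $\sigma^\vee$. Therefore:

(2) the form $\ell_\infty$ is nonzero; it transforms by $\delta_P$ under $P_C$, and by $\theta$ under
$$U_\infty=\exp(\tilde\n\oplus\Delta\m_1\oplus\tilde\m_{\geq2}).$$

Note that the central characters of $\sigma$ and $\sigma^\vee$ have cancelled.

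\subsection{Exchange of unipotent subgroups}

We pass from $U_\infty$ to $U$ by the method of \cite{GGS1}, keeping track of the action of $P_C$.

Decompose $\tilde\g$ into spaces $\tilde\g_{j,b}$, where $j$ is the weight for $h$ and $b$ the weight for $\lambda$. For a real number $r\geq0$, give $\tilde\g_{j,b}$ the degree $j+rb$. Let $\mathfrak w_r$ be the part of degree $1$ and $\mathfrak v_r$ the part of degree $>1$. For an isotropic subspace $\y\subset\mathfrak w_r$, put $U_r(\y)=\exp(\y\oplus\mathfrak v_r)$. Since $\tilde e$ pairs only with elements of degree $2$, the function $\theta$ is a character of this group.

\ass{Lemma}{Let $\y_1,\y_2$ be maximal isotropic subspaces of $\mathfrak w_r$ such that $P_C$ normalizes $U_r(\y_1)$ and $U_r(\y_2)$. Suppose that $V$ has a nonzero linear form of type $\theta$ under $U_r(\y_1)$ and of type $\chi_1$ under $P_C$. Then it has a nonzero linear form of type $\theta$ under $U_r(\y_2)$ and of type $\chi_1\cdot|\det(\y_2/\y_1\cap\y_2)|$ under $P_C$.}

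Proof. Let $\ell$ be the given form and put $\mathcal U=\exp(\mathfrak w_r\oplus\mathfrak v_r)$. By the Stone--von Neumann theorem, the smooth representations $\Ind_{U_r(\y_i)}^{\mathcal U}(\theta)$ are irreducible and coincide with the compactly induced ones. Moreover, integration against $\theta^{-1}$ over $U_r(\y_1\cap\y_2)\backslash U_r(\y_2)$ is an isomorphism from the first to the second.

The form $\ell$ defines a nonzero map from $V$ to the first representation. Hence
$$\ell'(v)=\int_{U_r(\y_1\cap\y_2)\backslash U_r(\y_2)}\theta(u)^{-1}\ell(uv)\,du$$
is a nonzero form. Its transformation law under $g\in P_C$ follows from the change of variable $u\mapsto gug^{-1}$. $\square$

Suppose that $r>0$. According to the sign of $b$, we have
$$\mathfrak w_r=\mathfrak w_r^-\oplus\tilde\m_1\oplus\mathfrak w_r^+ .$$
On $\mathfrak w_r^-$ we have $j>1$. So the radical $\mathfrak k_r$ of $\omega$ on $\mathfrak w_r$ lies in $\mathfrak w_r^+$, by 1.3. The subspaces
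$$\mathfrak w_r^+\oplus\Delta\m_1\qquad\text{and}\qquad\mathfrak w_r^-\oplus\Delta\m_1\oplus\mathfrak k_r$$
are maximal isotropic. The group $P_C$ normalizes the associated groups. Indeed, $M_C$ preserves these subspaces, and $\n_C$ strictly raises the degree.

Put $U_r^\pm=U_r(\mathfrak w_r^\pm\oplus\Delta\m_1)$. Outside a finite set of values of $r$, we have $\mathfrak w_r^\pm=0$, so that $U_r^+=U_r^-$. For every $r>0$ and small $\epsilon>0$,
$$U_{r+\epsilon}^\pm=U_r^+,\qquad U_{r-\epsilon}^\pm=U_r^- .$$
For $r$ large, these groups equal $U_\infty$.

Start from $\ell_\infty$ and let $r$ decrease. At each exceptional value, apply the lemma to the two subspaces above, and then forget the invariance under $\mathfrak k_r$. This passes from $U_r^+$ to $U_r^-$, and multiplies the character of $P_C$ by $|\det\mathfrak w_r^-|$. The sum of all the $\mathfrak w_r^-$ is $\bar\n_{\geq2}\oplus\bar\n_{\geq2}$, where $\bar\n$ is the nilradical opposite to $\n$.

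For $r>0$ small, we reach the group $U_0(\tilde\n_1\oplus\Delta\m_1)$. Apply the lemma once more, with $r=0$, to the Lagrangian subspaces $\tilde\n_1\oplus\Delta\m_1$ and $\Delta\g_1$ of $\tilde\g_1$. Both are stable under $P_C$. We obtain a nonzero form of type $\theta$ under $U$. It is invariant under $N_C$, and it transforms under $M_C$ by
$$|\det\n|\cdot|\det\bar\n_{\geq2}|^2\cdot|\det\bar\n_1| .\leqno(1)$$

As representations of $M_C$, we have $\n_j\simeq\n_{-j}$ and $\bar\n_j\simeq\n_j^*$. So (1) equals $|\det(\n_0\oplus\n_1)|$, where here the indices are the weights of $h$. By the theory of $\mathfrak{sl}_2$, the sum of these two weight spaces is isomorphic to $\n^e$ as a representation of $M_C$. Thus (1) equals $\chi$, and Proposition 3.1 is proved. $\square$

\subsection{The character $\chi$ is dominant}

We identify the positive characters of $M_C$ with the elements of $X^*(A_M)\otimes\mathbb R$. Write
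$$\Ind_{P_C}^C(\chi)=I_{P_C}^C(\nu).$$

\ass{Lemma}{We have $\langle\nu,\alpha^\vee\rangle>0$ for every root $\alpha$ of $A_M$ in $N_C$.}

Proof. We have $\g^e=\cc\oplus E$, where $E=\g^e\cap\g_{<0}$ is a representation of $C$. Then $\n^e=\n_C\oplus E^+$, where $E^+$ is the part of $E$ on which $\lambda$ has positive weights. So $\nu=\rho_C+\mu$, where $\rho_C$ is the half-sum of the roots in $N_C$ and $\mu$ is the sum of the weights of $E^+$, both counted with multiplicities.

It is enough to show that $\langle\mu,\alpha^\vee\rangle\geq0$. Let $\beta$ be a weight of $E^+$ with $\langle\beta,\alpha^\vee\rangle<0$. Then
$$s_\alpha\beta=\beta-\langle\beta,\alpha^\vee\rangle\alpha$$
is a weight of $E$ with the same multiplicity, and it is positive on $\lambda$. So it is a weight of $E^+$. The contributions of $\beta$ and $s_\alpha\beta$ to $\langle\mu,\alpha^\vee\rangle$ cancel. All the remaining contributions are nonnegative. $\square$

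\section{Proof of the theorems}

\subsection{Principal series at a dominant point}

The following lemma belongs to the theory of regular principal series, cf. \cite{Ro} and \cite{MW}. We give a proof because $C$ need not be quasi-split.

\ass{Lemma}{Let $C$ be a connected reductive group, $P_C=M_CN_C$ a minimal parabolic subgroup, and $\nu$ a strictly dominant positive character of $M_C$. Every nonzero subrepresentation of $I(\nu)=I_{P_C}^C(\nu)$ has an irreducible subquotient $\tau$ with $d(\tau)=\dim N_C$.}

Proof. Call the constituents of the Jacquet module along $P_C$ the exponents of a representation. The exponents of $I(\nu)$ are the $w\nu$, for $w$ in the relative Weyl group, and they are distinct. Each irreducible constituent of $I(\nu)$ has at least one exponent, and each exponent belongs to exactly one constituent. The representations $I(w\nu)$ all have the same constituents.

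Let $\tau$ be the constituent with exponent $\nu$. By Frobenius reciprocity, it is a subquotient of every nonzero subrepresentation of $I(\nu)$. We have
$$\dim I(\nu)^{K_n}=|P_C\backslash C/K_n|\asymp q^{2n\dim N_C}.$$
By 1.2(4), it is enough to prove that $d(\tau')<\dim N_C$ for every other constituent $\tau'$.

Choose an exponent $w\nu$ of $\tau'$ with $w$ of minimal length. Then $w\ne1$. Choose a simple root $\beta$ such that $s_\beta w$ is shorter than $w$. We have $\langle w\nu,\beta^\vee\rangle<0$, and $s_\beta w\nu$ is not an exponent of $\tau'$.

Let $Q=LN_Q$ be the standard parabolic subgroup attached to $\beta$. Some constituent of $r_Q(\tau')$ has the exponent $w\nu$ and not the exponent $s_\beta w\nu$. So the principal series of $L$ induced from $w\nu$ is reducible.

In semisimple rank one, the principal series induced from a regular positive character is reducible only when that character agrees with $\pm\rho_L$ on $\beta^\vee$ (\cite{Ca}, Proposition 3.5). Here the sign is negative. So this principal series contains a character $\eta$ of $L$. Then $I_Q^C(\eta)\subset I(w\nu)$ has the exponent $w\nu$, and hence has $\tau'$ as a constituent. By 1.2(4),
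$$d(\tau')\leq\dim Q\backslash C<\dim N_C .\qquad\square$$

\subsection{Proof of the second theorem}

We use the notation of 3.1. By Proposition 3.1 and Frobenius reciprocity, there is a nonzero $C$-equivariant map
$$V_{U,\theta}\longrightarrow\Ind_{P_C}^C(\chi).$$
By Lemmas 3.4 and 4.1, the representation $V_{U,\theta}$ has an irreducible subquotient $\tau$ with $d(\tau)=\dim N_C$.

Apply Proposition 2.1. We have $d(V)=d(\pi)+d(\pi')$ and $\dim\tilde G\cdot\tilde e=2\dim G\cdot e$. We obtain
$$d(\pi)+d(\pi')\ \geq\ \dim G\cdot e+\dim N_C .\leqno(1)$$

Decompose $\n$ under the triple into irreducible representations, of dimensions $k_1,\dots,k_l$. The same dimensions occur in $\bar\n$. By 1.4(1),
$$\dim G\cdot e=2d(\sigma)+2\sum_i(k_i-1).$$
Moreover, $\dim N_C$ is the number of indices $i$ with $k_i=1$. So (1) can be rewritten as
$$d(\pi)+d(\pi')\ \geq\ \dim N+2d(\sigma)+\sum_{k_i\geq3}(k_i-2).\leqno(2)$$
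This proves the second theorem, in a slightly stronger form. $\square$

\subsection{The cuspidal term}

Let $N_0^M$ be the unipotent radical of a minimal parabolic subgroup of $M$. We show that
$$2d(\sigma)\geq\dim N_0^M+\rk M .\leqno(1)$$

Choose this minimal parabolic subgroup inside the parabolic subgroup with Lie algebra $\m_{\geq0}$. Let $A_0$ be a maximal split torus in it, and put $S=A_0N_0^M$.

Since $\m^e\subset\m_{\leq0}$, the stabilizer of $e$ in $S$ has its Lie algebra in $\m^e\cap\m_0$. So the identity component of this stabilizer lies in $M_C$. It is a split solvable group, and $M_C$ is anisotropic modulo $A_M$. It is therefore equal to $A_M$. Hence
$$\dim M\cdot e\geq\dim S-\dim A_M,$$
which is (1).

\subsection{Conclusion}

Let $\pi$ be irreducible. By 1.5(1), the second theorem applies with $\pi'=\hat\pi$. Since $\dim N_0=\dim N+\dim N_0^M$, the inequality of the first theorem follows from 4.3(1).

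Suppose that $[\g,\g]$ is simple over $F$ and that $d(\pi)+d(\hat\pi)=\dim N_0$. Then $\rk M=0$. So $P$ is minimal, $e=0$ and $C=G$. Proposition 2.1 provides orbits $\cO_i\subset\WF(\pi_i)$ and a point $s\in\cO_1\times\cO_2$ such that
$$2\dim N_0\leq\dim G\cdot s\leq\dim\cO_1+\dim\cO_2\leq2\dim N_0 .$$
Thus $\dim\cO_i=2d(\pi_i)$, and $G\cdot s$ is open in $\cO_1\times\cO_2$.

The function $(X_1,X_2)\mapsto\langle X_1,X_2\rangle$ is constant on this open set. It is zero there, as one sees by multiplying $X_1$ by a square close to $1$. The open set is Zariski dense in the product of the two geometric orbits. So the ideals of $[\g,\g]$ spanned by $\cO_1$ and $\cO_2$ are orthogonal, and one of them is zero. By 1.2(4), $\pi$ or $\hat\pi$ is finite-dimensional.

Conversely, suppose that one of the two representations is finite-dimensional. Then both are constituents of a representation induced from a finite-dimensional representation of a minimal parabolic subgroup. By 1.2(4), their Gelfand--Kirillov dimensions add up to at most $\dim N_0$. This completes the proof of the first theorem. $\square$

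\section{Examples and consequences}

\subsection{Sharpness}

Equality holds in the first theorem for the trivial representation, where $\rk M=0$. It also holds for every cuspidal representation of $SL(2)$, where it reads $1+1=1+1$.

For an example of higher rank, let $G$ be split adjoint of type $C_4$, with $p$ large. Let $\pi$ be a unipotent cuspidal representation attached to the parahoric subgroup of type $C_2\times C_2$. By \cite{CMO2}, its wave front set is given by the partition $(2,2,2,2)$. This orbit has dimension $20$. Since $\hat\pi=\pi$, the theorem reads
$$10+10=16+4 .$$

This example also explains why the theorems are stated in terms of dimensions. One might expect the wave front set of $\hat\pi$ to contain the Spaltenstein dual of that of $\pi$. Here this fails, because the dual partition is $(4,4)$.

\subsection{Two lower bounds for a single representation}

Suppose that $\sigma$ is unitary. Every irreducible component $\pi$ of $I_P^G(\sigma)$ is then both a subrepresentation and a quotient. So
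$$d(\pi)\geq\tfrac12\dim N+d(\sigma).$$
By 1.5(1), the same bound holds for any irreducible $\pi$ with cuspidal support $(M,\sigma)$ such that $\hat\pi\simeq\pi$, whether or not $\sigma$ is unitary.

Next, suppose that $\pi$ has a Langlands parameter. Let $\cO_\pi^*$ be the Barbasch--Vogan dual of its nilpotent orbit. The conjecture of \cite{CK} and \cite{HLLS}, applied to $\hat\pi$, gives $2d(\hat\pi)\leq\dim\cO_\pi^*$. Whenever it holds for $\hat\pi$, the first theorem gives a lower bound for $\pi$ in terms of its own parameter and its cuspidal support:
$$d(\pi)\geq\dim N_0+\rk M-\tfrac12\dim\cO_\pi^* .$$

\subsection{Speh representations}

Let $G=GL(mk)$ and let $\rho$ be a cuspidal representation of $GL(k)$. Let $\pi$ be the generalized Steinberg representation attached to a segment of length $m$ on $\rho$. Then $e$ has the partition $(k^m)$ and $C=GL(m)$.

By \cite{MW}, the representation $\pi$ has the regular orbit in its wave front set, and $\WF(\hat\pi)$ is the closure of $G\cdot e$. One finds
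$$d(\pi)+d(\hat\pi)=\dim G\cdot e+k\binom m2,\qquad\dim N_C=\binom m2,\qquad\dim\n^e=k\binom m2 .$$
So for $m\geq2$, the inequality 4.2(1) is an equality exactly when $k=1$. It becomes an equality for all $k$ if $\dim N_C$ is replaced by $\dim\n^e$. We do not know whether 4.2(1) remains true in general after this replacement.

\end{document}
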